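# Lifting homomorphisms of abelian varieties to characteristic zero

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$ and let $f\colon A\to B$ be a homomorphism of abelian varieties over $k$. We call $f$ *liftable* if, after an extension of $k$, it is a fibre of a homomorphism of abelian schemes over an integral domain of characteristic zero. By Mumford [Mu] and Norman and Oort [NO], each of $A$ and $B$ can be lifted, together with any given polarization. The question is whether the two liftings can be chosen so that $f$ lifts as well. For an isogeny this asks whether an abelian variety lifts together with a given finite subgroup scheme. The subgroup scheme alone always lifts, by Oort and Mumford [OM].

The answer is known to be positive for ordinary abelian varieties (by the Serre–Tate canonical lifting), for elliptic curves [KM], and for separable isogenies (compare [LZ]). For $p$-isogenies respecting polarizations of degree prime to $p$, the question has been studied in connection with congruence relations, see [FC] VII and [BW] (7.9). Endomorphisms need not lift as endomorphisms ([Oo2], [CCO]), but this does not answer our question, since source and target may be lifted differently. To our knowledge the general case has remained open, even for isogenies.

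We determine here the dimensions in which all homomorphisms lift. The *rank* of a homomorphism is the dimension of its image.

**Theorem A**: *Let $p$ be any prime and let $0\le r\le\min(a,b)$. The following are equivalent:*

*(i) Over every algebraically closed field $k$ of characteristic $p$, every homomorphism of rank $r$ from an abelian variety of dimension $a$ to one of dimension $b$ is liftable.*

*(ii) We have $r\le 1$, or $r=2$ and $a+b\le5$, or $r=a=b=3$.*

*If (ii) holds, a lifting exists over a discrete valuation ring finite over $W(k)$.*

In particular, all isogenies in dimension $g$ lift if and only if $g\le3$. For isogenies and for abelian subvarieties we obtain more precise statements.

**Theorem B**: *(1) An isogeny of $g$-dimensional abelian varieties lifts, together with any given polarization of its target, if the $p$-rank is at least $g-3$, or if $g=4$ and the varieties are not supersingular.*

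*(2) For every $g\ge4$ there are isogenous supersingular abelian varieties $A$ and $B$ of dimension $g$ which have no isogenous liftings. More precisely, every homomorphism between the geometric generic fibres of liftings of $A$ and $B$ over a common base has rank at most $1$.*

**Theorem C**: *All pairs consisting of an abelian variety of dimension $g$ in characteristic $p$ and an abelian subvariety of dimension $r$ are liftable if and only if $r(g-r)\le g$.*

Our non-liftable homomorphisms are defined over transcendental extensions of $\mathbb F_p$. We do not decide whether there are any over finite fields. Over finite fields we only obtain isogenies which do not lift together with a prescribed polarization (5.8).

The proof has three steps. First we compute how many moduli a homomorphism can have, using the dimension formulas of Oort [Oo3], [Oo4] for central leaves and of Viehmann [Vi] for Rapoport–Zink spaces. For a single abelian variety this count is due to Oort [Oo4], and in the supersingular case to Oda and Oort [OO]. For a homomorphism, source and target move independently in their isogeny classes. This can give more moduli than are available in characteristic zero.

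Secondly we bound from below the dimension of a moduli space of homomorphisms, by counting equations. For homomorphisms of arbitrary rank the obvious count is too weak, and we improve it by a suitable choice of polarizations.

Thirdly we compare the two bounds. Deducing liftability from such a comparison is the method of [NO]. For spaces of isogenies, the technique of comparing a lower bound for all components with an upper bound obtained from source and target is used by Bültel and Wedhorn in the proof of [BW] (7.8).

Chapter 1 fixes notations and states the results which we quote. Chapters 2 and 3 contain the first two steps. In chapter 4 we derive a criterion in terms of Newton polygons (4.4), and in chapter 5 we evaluate it and prove the theorems.

## 1 Notations

**(1.1)** We fix a prime $p$, which may be $2$, and an integer $N\ge3$ prime to $p$. Algebraically closed fields of characteristic $p$ are regarded as extensions of a fixed algebraic closure $\mathbb F$ of $\mathbb F_p$. Abelian varieties of dimension zero are allowed. We set
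$$d(g)=\frac{g(g+1)}2,\qquad d(s,r,t)=d(s)+d(r)+d(t).$$
Let $\mathcal A_{g,e}$ be the fine moduli scheme over $\mathbb Z_{(p)}$ of abelian schemes of dimension $g$ with a polarization of degree $e^2$ and a level $N$ structure ([MFK] chap. 7). It is of finite type, and its generic fibre has dimension $d(g)$. The integer $e$ may be divisible by $p$.

**(1.2)** Let $k\subset k'$ be algebraically closed fields. The group of homomorphisms between two abelian varieties over $k$ does not change under base change to $k'$, and the same holds for $p$-divisible groups. We refer to this as *rigidity*. For an abelian variety $A$ over $k$, every abelian subvariety of $A_{k'}$ is the image of an endomorphism and hence is defined over $k$. So is every finite subgroup scheme of $A_{k'}$ whose order is invertible in $k$.

**(1.3)** For a homomorphism $f\colon A\to B$ over an algebraically closed field we put
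$$K=(\ker f)^0_{\rm red},\qquad I=f(A),\qquad Q=B/I,$$
and we write $f=j\circ\pi$ with $\pi\colon A\to I$ surjective and $j\colon I\to B$ the inclusion. Then $A$ is isogenous to $K\times I$ and $B$ is isogenous to $I\times Q$. The triple $(s,r,t)=(\dim K,\dim I,\dim Q)$ is the *type* of $f$. Thus $a=\dim A=r+s$ and $b=\dim B=r+t$.

The type is locally constant in families, because $2r$ is the rank of the map induced on $\ell$-adic Tate modules, for $\ell$ invertible on the base.

**(1.4)** Let $k$ be algebraically closed of characteristic $p$. A *lifting* of a homomorphism $f$ over $k$ consists of an integral domain $R$ of characteristic zero, a homomorphism $\tilde f\colon\tilde A\to\tilde B$ of abelian schemes over $R$, a ring homomorphism $R\to k'$ to an algebraically closed extension of $k$, and an isomorphism $\tilde f\otimes_Rk'\cong f\otimes_kk'$. Liftings of abelian varieties, with or without additional data, are defined in the same way. We always mean abelian schemes and not merely formal abelian schemes.

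**(1.5)** A *symmetric Newton polygon of dimension $g$* is a convex piecewise linear function $\xi$ on $[0,2g]$, with slopes in $[0,1]$ and break points in $\mathbb Z^2$, such that $\xi(0)=0$ and $\xi(2g-x)=\xi(x)+g-x$. Its slopes on $[0,g]$ are at most $1/2$.

We write $\xi'\le\xi$ for the pointwise inequality. By Grothendieck's specialization theorem, Newton polygons can only go up under specialization. The polygon $\xi\oplus\xi'$ has as its slopes those of $\xi$ together with those of $\xi'$. The supersingular polygon $x\mapsto x/2$ of dimension $g$ is denoted by $\sigma_g$. We define
$$h(\xi)=2\sum_{x=1}^{g}\xi(x),\qquad c(\xi)=d(g)-h(\xi),\qquad i(\xi)=2\sum_{x=1}^{g-1}\lfloor\xi(x)\rfloor+\lfloor\xi(g)\rfloor .$$
Adding an ordinary polygon to $\xi$ changes neither $h(\xi)$ nor $i(\xi)$.

The *Newton type* of a homomorphism in characteristic $p$ is the triple $(\alpha,\beta,\gamma)$ of the Newton polygons of $K$, $I$ and $Q$. Such triples are ordered componentwise.

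**(1.6)** By Honda–Tate theory, every symmetric Newton polygon $\xi$ is that of an abelian variety over $\mathbb F$. We choose one for each $\xi$ and denote its $p$-divisible group by $X_\xi$.

**Theorem** (Oort; [Oo3] Theorems 2.2, 3.3, 3.13, and [Oo4]): *For every $e$, the set of points of $\mathcal A_{g,e}\otimes\mathbb F$ whose $p$-divisible group is geometrically isomorphic to $X_\xi$ is locally closed. If it is nonempty, it has pure dimension $c(\xi)$.*

By the choice of $X_\xi$ this set is nonempty for some $e$.

**(1.7)** Let $X$ be a $p$-divisible group with symmetric Newton polygon $\xi$ over an algebraically closed field $k_0$. Let $M(X)$ be the reduced scheme underlying its Rapoport–Zink space ([RZ] Theorem 2.16). It is locally of finite type over $k_0$. Its points with values in a field $k\supset k_0$ are the isomorphism classes of pairs $(Y,\rho)$, where $\rho\colon X_k\to Y$ is a quasi-isogeny. No polarization is involved.

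**Theorem** (Viehmann; [Vi] Theorem B): *The scheme $M(X)$ has pure dimension $i(\xi)$.*

The formula of [Vi] is $\langle\rho,\mu-\nu\rangle-\frac12\,\mathrm{def}$, where $\mathrm{def}$ is $2g$ minus the number of simple summands of the isocrystal. The first term equals $\sum_{x=1}^{2g-1}(\xi(x)-\max(0,x-g))$. A simple summand of height $n$ contributes $(n-1)/2$ to the sum of the fractional parts of the $\xi(x)$. So the dimension is $\sum_{x=1}^{2g-1}(\lfloor\xi(x)\rfloor-\max(0,x-g))$, which is $i(\xi)$ by symmetry.

## 2 The number of moduli of a homomorphism

**(2.1)** Let $A_1,\dots,A_n$ be abelian varieties over an algebraically closed field $k$ of any characteristic. By a *field of definition* we mean an algebraically closed subfield of $k$ over which all $A_\nu$ have models. Choose polarizations and level structures. They give a $k$-valued point of a product of schemes $\mathcal A_{g,e}$. Let $x$ be its image.

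**Lemma**: *The algebraic closure of $\kappa(x)$ in $k$ is the smallest field of definition.*

*Proof*: It is a field of definition because the moduli schemes are fine. Conversely, the polarizations and level structures descend to every field of definition $k_0$ by (1.2). Hence $\kappa(x)\subset k_0$. ∎

We call this field the *minimal field* of $(A_1,\dots,A_n)$ and denote its transcendence degree over the prime field by $\operatorname{td}(A_1,\dots,A_n)$. By the lemma, neither depends on the polarizations, and neither changes if $k$ is enlarged. For $f\colon A\to B$, the varieties $K$, $I$, $Q$ are defined over the minimal field of $(A,B)$, by rigidity.

**(2.2) Lemma**: *If $f\colon A\to B$ has type $(s,r,t)$ and $k$ has characteristic zero, then $\operatorname{td}(A,B)\le d(s,r,t)$.*

*Proof*: By (2.1) and (1.1) we have $\operatorname{td}(K,I,Q)\le d(s,r,t)$. The varieties $A$ and $B$ are quotients of $K\times I$ and $I\times Q$ by finite subgroups. By (1.2) they are defined over the minimal field of $(K,I,Q)$. ∎

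**(2.3) Lemma**: *Let $\tilde A_1,\dots,\tilde A_n$ be abelian schemes over an integral domain $R$ of characteristic zero. Let $\Omega$ be an algebraic closure of its field of fractions, and let $R\to k$ be a homomorphism to an algebraically closed field of characteristic $p$. Then*
$$\operatorname{td}(\tilde A_{1,k},\dots,\tilde A_{n,k})\le\operatorname{td}(\tilde A_{1,\Omega},\dots,\tilde A_{n,\Omega}).$$

*Proof*: After inverting the integers prime to $p$ and passing to a subring, we may assume that $R$ is of finite type over $\mathbb Z_{(p)}$. Replace $R$ by its normalization in a finite extension of its field of fractions over which all $N$-torsion points are rational. The map to $k$ extends, as $k$ is algebraically closed. Now the $\tilde A_\nu$ have level structures. They also have polarizations, since an abelian scheme over a normal noetherian base is projective ([Ra] XI 1.4).

We obtain a morphism from $\operatorname{Spec}R$ to a product of schemes $\mathcal A_{g,e}$. Let $Z$ be the reduced closure of its image. By (2.1), the generic fibre of $Z$ has dimension $\operatorname{td}(\tilde A_{1,\Omega},\dots,\tilde A_{n,\Omega})$. As $Z$ is integral, flat and of finite type over $\mathbb Z_{(p)}$, its special fibre has at most this dimension. It contains the point defined by $R\to k$, so the claim follows from (2.1). ∎

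**(2.4)** From now on $k$ is algebraically closed of characteristic $p$. We call an abelian variety $S$ over $k$ with Newton polygon $\xi$ *standard* if $S[p^\infty]\cong X_\xi\otimes k$. By (1.6) and (2.1), a standard variety satisfies $\operatorname{td}(S)\le c(\xi)$.

**Lemma**: *Every abelian variety $A$ over $k$ is isogenous to a standard one. Every standard variety isogenous to $A$ is defined over the minimal field of $A$.*

*Proof*: Let $A_0$ be a model of $A$ over its minimal field $k_0$. By the Dieudonné–Manin classification there is an isogeny $A_0[p^\infty]\to X_\xi\otimes k_0$. The quotient $S_0$ of $A_0$ by its kernel is standard.

Let $S$ be any standard variety isogenous to $A$, and choose an isogeny $u\colon S_{0,k}\to S$. The $p$-primary part of $\ker u$ is the kernel of an isogeny $S_0[p^\infty]\otimes k\to X_\xi\otimes k$. By rigidity this isogeny is defined over $k_0$. The part of $\ker u$ of order prime to $p$ is also defined over $k_0$. Hence so is $S$. ∎

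**(2.5) Lemma**: *Let $S$ be an abelian variety with Newton polygon $\xi$ over an algebraically closed field $k_0$.*

*(1) Let $k\supset k_0$ and let $A$ be isogenous to $S_k$. Then $A$ has a field of definition which contains $k_0$ and has transcendence degree at most $i(\xi)$ over $k_0$.*

*(2) There are an algebraically closed extension $k_1$ of $k_0$ of transcendence degree $i(\xi)$ and an abelian variety $A$ isogenous to $S_{k_1}$ with the following property. For every algebraically closed $k\supset k_1$, each field of definition of $A_k$ which contains $k_0$ also contains $k_1$.*

*Proof*: Put $M=M(S[p^\infty])$.

(1) An isogeny $u\colon S_k\to A$ defines a point of $M(k)$. By (1.7) this point is rational over an algebraically closed subfield $k_1\supset k_0$ of transcendence degree at most $i(\xi)$ over $k_0$. So it comes from a pair $(Y,\rho)$ over $k_1$. By rigidity $\rho$ is an isogeny, and $(\ker\rho)_k$ is the $p$-primary part of $\ker u$. Thus $\ker u$ and $A$ are defined over $k_1$.

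(2) Let $k_1$ be an algebraic closure of the residue field at a generic point of $M$, and let $(Y,\rho)$ be the corresponding pair. Multiplying $\rho$ by $p$ defines an automorphism of $M$, so we may assume that $\rho$ is an isogeny. Put $A=S_{k_1}/\ker\rho$. If $A_k$ is defined over $k'\supset k_0$, then by rigidity so is the quotient map $S_k\to A_k$. The point $(Y,\rho)\in M(k)$ is then rational over $k'$, whence $k_1\subset k'$. ∎

**(2.6) Proposition**: *Let $\alpha,\beta,\gamma$ be symmetric Newton polygons.*

*(1) If $f\colon A\to B$ has Newton type $(\alpha,\beta,\gamma)$, then*
$$\operatorname{td}(A,B)\le c(\alpha)+c(\beta)+c(\gamma)+i(\alpha\oplus\beta)+i(\beta\oplus\gamma).$$

*(2) Equality holds for some $f$ of this Newton type over some $k$.*

*(3) If $f$ is a closed immersion, then $\operatorname{td}(A,B)\le c(\beta)+c(\gamma)+i(\beta\oplus\gamma)$.*

*Proof*: Choose standard varieties $S_\alpha,S_\beta,S_\gamma$ isogenous to $K,I,Q$. Their minimal field has transcendence degree at most $c(\alpha)+c(\beta)+c(\gamma)$. As $A$ is isogenous to $S_\alpha\times S_\beta$ and $B$ to $S_\beta\times S_\gamma$, two applications of (2.5)(1) give (1). In case (3) we have $\operatorname{td}(A,B)=\operatorname{td}(B)$ by (1.2), and one application suffices.

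For (2), take the product of three nonempty sets as in (1.6), one for each of $\alpha,\beta,\gamma$. Let $k_0$ be an algebraic closure of the residue field at a generic point of this product. We obtain standard varieties $S_\alpha,S_\beta,S_\gamma$ whose minimal field is $k_0$, of transcendence degree $c(\alpha)+c(\beta)+c(\gamma)$.

Apply (2.5)(2) to $S_\alpha\times S_\beta$ over $k_0$ to get $A$ over $k_1$. Apply it again to $S_\beta\times S_\gamma$ over $k_1$ to get $B$ over $k_2$. Over $k=k_2$ let $f$ be a composition
$$A\longrightarrow S_\alpha\times S_\beta\longrightarrow S_\beta\longrightarrow S_\beta\times S_\gamma\longrightarrow B$$
of an isogeny, the projection, the inclusion and an isogeny. Its varieties $K,I,Q$ are isogenous to $S_\alpha,S_\beta,S_\gamma$.

Let $k'$ be the minimal field of $(A,B)$. As $K,I,Q$ are defined over $k'$, so are $S_\alpha,S_\beta,S_\gamma$ by (2.4). Hence $k_0\subset k'$. The defining property of $A$ now gives $k_1\subset k'$, and that of $B$ gives $k_2\subset k'$. So $k'=k_2$, which has the required transcendence degree. ∎

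## 3 Deformations of a homomorphism

**(3.1)** Put $W=W(k)$. The deformation functor of an abelian variety of dimension $g$ over $k$ is pro-represented by a power series ring over $W$ in $g^2$ variables ([Oo1] 2.2).

Let $(P,\mathfrak m)$ be a complete local noetherian $W$-algebra with residue field $k$. Let $Y,Z$ be formal abelian schemes over $P$, and let $u\colon Y_k\to Z_k$ be a homomorphism. For a local homomorphism $P\to R$ to an Artinian ring with residue field $k$, there is at most one lifting of $u$ to $R$. There is an ideal $\mathfrak a(u)\subset\mathfrak m$ such that a lifting exists if and only if $\mathfrak a(u)R=0$. This follows from the Serre–Tate theorem and [RZ] Proposition 2.9, applied to the automorphism $(y,z)\mapsto(y,z+u(y))$ of $Y_k\times Z_k$.

**(3.2)** The following lemma is due to Mumford (see [Oo1] 2.3). We include the proof to make clear that it holds for $p=2$. For a line bundle $L$ on an abelian scheme, $\varphi_L$ denotes the associated homomorphism to the dual.

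**Lemma**: *Let $R\to R'$ be a surjection of local Artinian rings with residue field $k$, whose kernel $J$ is killed by the maximal ideal. Let $Y$ be an abelian scheme over $R$ and $L'$ a line bundle on $Y_{R'}$. Then $\varphi_{L'}$ lifts to $R$ if and only if $L'$ does.*

*Proof*: If $L$ lifts $L'$, then $\varphi_L$ lifts $\varphi_{L'}$. Conversely, let $\varphi$ lift $\varphi_{L'}$. The pullback of the Poincaré bundle by $1\times\varphi$ lifts $m^*L'\otimes p_1^*L'^{-1}\otimes p_2^*L'^{-1}$. So the obstruction to lifting $L'$, an element of $H^2(Y_k,\mathcal O)\otimes J$, is killed by $m^*-p_1^*-p_2^*$. On $H^2(Y_k,\mathcal O)=\bigwedge^2H^1(Y_k,\mathcal O)$ this map is $x\wedge y\mapsto x\otimes y-y\otimes x$, which is injective in every characteristic. ∎

**(3.3) Lemma**: *Keep the notations of (3.1).*

*(1) The ideal $\mathfrak a(u)$ can be generated by $\dim Y_k\cdot\dim Z_k$ elements.*

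*(2) Let $j\colon I\to Y$ be a homomorphism of formal abelian schemes over $P$, of relative dimensions $r\ge0$ and $g$, such that $j_k$ is a closed immersion. Let $\lambda$ be a polarization of $Y_k$ with $\mathfrak a(j_k^*\lambda)=0$. Then $\mathfrak a(\lambda)$ can be generated by $\binom g2-\binom r2$ elements.*

For $r=0$, part (2) is Mumford's bound ([Oo1] 2.3).

*Proof*: Let $\mathfrak a$ be the ideal in question. By the Artin–Rees lemma we can choose $n$ with $\mathfrak a\cap\mathfrak m^n\subset\mathfrak m\mathfrak a$. Put
$$R=P/(\mathfrak m\mathfrak a+\mathfrak m^n),\qquad R'=P/(\mathfrak a+\mathfrak m^n).$$
The kernel of $R\to R'$ is $J=\mathfrak a/\mathfrak m\mathfrak a$, and the homomorphism lifts to $R'$.

Suppose that we have a $k$-vector space $T$ and an element $o\in T\otimes J$ such that, for each subspace $J_1\subset J$ with $o\in T\otimes J_1$, the homomorphism lifts to $R/J_1$. We can choose such a $J_1$ with $\dim J_1\le\dim T$. Let $\mathfrak a_1$ be its inverse image in $\mathfrak a$. The defining property of $\mathfrak a$ gives $\mathfrak a\subset\mathfrak a_1+\mathfrak m^n$. Hence $\mathfrak a=\mathfrak a_1+(\mathfrak a\cap\mathfrak m^n)=\mathfrak a_1$, so $J=J_1$. By Nakayama's lemma, $\mathfrak a$ can then be generated by $\dim T$ elements.

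For (1), let $o$ be the obstruction to lifting the homomorphism from $R'$ to $R$ as a morphism of schemes. It lies in $T\otimes J$ with $T=H^1(Y_k,\mathcal O)\otimes\operatorname{Lie}Z_k$. A lifting as a morphism becomes a homomorphism after a translation ([MFK] Corollary 6.4). So $o$ has the required property.

For (2), write $\lambda=\varphi_{L_0}$. By (3.2) and induction on the length, $L_0$ lifts to a line bundle $L'$ on $Y_{R'}$. Let $o\in H^2(Y_k,\mathcal O)\otimes J$ be the obstruction to lifting $L'$ to $R$. It has the required property. By assumption $\varphi_{j^*L'}$ lifts to $R$, so $j^*L'$ lifts by (3.2). Therefore $o\in T\otimes J$, where
$$T=\ker\bigl(H^2(Y_k,\mathcal O)\to H^2(I_k,\mathcal O)\bigr).$$
As $j_k$ is a closed immersion, its dual $Y_k^\vee\to I_k^\vee$ is smooth and surjective. Thus $H^1(Y_k,\mathcal O)\to H^1(I_k,\mathcal O)$ is surjective, and so is its second exterior power. Hence $\dim T=\binom g2-\binom r2$. ∎

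**(3.4)** Let $f=j\circ\pi\colon A\to I\to B$ be as in (1.3). A polarization $\lambda_A$ of $A$ determines a polarization $\theta$ of $I$ by
$$\mu=\deg(\lambda_A)\,\lambda_A^{-1},\qquad \nu=\pi\circ\mu\circ\pi^\vee,\qquad \theta=\deg(\nu)\,\nu^{-1}.$$
Indeed $\mu$ is a polarization of $A^\vee$, and $\nu$ is its pullback by the finite homomorphism $\pi^\vee$. A finite locally free commutative group scheme is killed by its order, so these formulas make sense on every deformation of $(A,\lambda_A,I,\pi)$. Hence *$\theta$ lifts to every such deformation*.

We call a pair $(\lambda_A,\lambda_B)$ of polarizations of $A$ and $B$ *adapted to $f$* if one of the following holds:

(a) $j^*\lambda_B$ is an integral multiple of $\theta$.

(b) The kernel of $f$ is finite and $\lambda_A=f^*\lambda_B$.

Adapted pairs always exist. To see this, choose any $\lambda_A$, a polarization $\lambda_Q$ of $Q$, and a homomorphism $q\colon B\to I$ such that $q\circ j$ is multiplication by an integer $n>0$. Together with the projection to $Q$, the map $q$ gives an isogeny $B\to I\times Q$. Let $\lambda_B$ be the pullback of $\theta\times\lambda_Q$. Then $j^*\lambda_B=n^2\theta$.

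**(3.5)** Let $\mathcal D$ be the scheme over $\mathbb Z_{(p)}$ which classifies the following data:

- polarized abelian schemes $(A,\lambda_A)$, $(I,\lambda_I)$, $(B,\lambda_B)$ of dimensions $a$, $r$, $b$, with level $N$ structures and with polarizations of arbitrary degrees;
- a surjective homomorphism $\pi\colon A\to I$;
- a homomorphism $j\colon I\to B$ which is a closed immersion and satisfies $j^*\lambda_B=\lambda_I$.

Homomorphisms between projective abelian schemes are represented by a scheme which is locally of finite type and unramified over the base. So $\mathcal D$ exists, and it is locally of finite type and unramified over a disjoint union of products of three schemes $\mathcal A_{g,e}$.

For a point $y\in\mathcal D$, let $f_y\colon A_y\to B_y$ be the homomorphism $j\circ\pi$ over an algebraic closure of $\kappa(y)$. As $I_y$ is an abelian subvariety of $B_y$, (1.2) and (2.1) give
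$$\operatorname{trdeg}\kappa(y)=\operatorname{td}(A_y,B_y).\tag{3.5.1}$$

**(3.6) Proposition**: *Let $x\in\mathcal D(k)$ be given by a homomorphism $f$ of type $(s,r,t)$, an adapted pair of polarizations, and any level structures. Let $\mathcal O$ be the completed local ring of $\mathcal D\otimes W$ at $x$. Then*
$$\dim\mathcal O\ge1+d(s,r,t).$$

*Proof*: The ring $\mathcal O$ pro-represents the deformations of $(A,\lambda_A,I,B,\lambda_B,\pi,j)$. The deformations of the three varieties $A,I,B$ are pro-represented by a power series ring over $W$ in $a^2+r^2+b^2$ variables. By (3.3)(1), the lifting of $\pi$ and $j$ is expressed by $ar+rb$ equations.

In case (a), the lifting of $\lambda_A$ is expressed by $\binom a2$ further equations. Over the resulting quotient ring $\theta$ lifts, and hence so does $j^*\lambda_B$. By (3.3)(2), the lifting of $\lambda_B$ then requires only $\binom b2-\binom r2$ equations.

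In case (b), the lifting of $\lambda_B$ is expressed by $\binom b2$ equations, and then $\lambda_A=f^*\lambda_B$ lifts automatically. Here $a=r$.

So in both cases Krull's theorem gives
$$\dim\mathcal O\ge1+a^2+r^2+b^2-ar-rb-\binom a2-\binom b2+\binom r2 .$$
We have $a^2-ar-\binom a2=d(s)-\binom r2$ and $b^2-rb-\binom b2=d(t)-\binom r2$. As $r^2-\binom r2=d(r)$, the right hand side equals $1+d(s,r,t)$. ∎

## 4 A criterion for liftability

**(4.1) Proposition**: *Let $x$ be as in (3.6). Assume that $\operatorname{td}(A_y,B_y)\le d(s,r,t)$ for every point $y\in\mathcal D\otimes\mathbb F_p$ which specializes to the image of $x$. Then $(f,\lambda_A,\lambda_B)$ lifts to a discrete valuation ring finite over $W$.*

*Proof*: By (3.5.1), every irreducible component of $\mathcal D\otimes\mathbb F_p$ through the image of $x$ has dimension at most $d(s,r,t)$. Hence, by (3.6),
$$\dim\mathcal O/p\mathcal O\le d(s,r,t)<\dim\mathcal O .$$
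So $p$ is not nilpotent in $\mathcal O$, and there is a prime ideal $\mathfrak q$ with $p\notin\mathfrak q$ and $\dim\mathcal O/\mathfrak q=1$. The ring $\mathcal O/\mathfrak q$ is complete, and its quotient by $p$ has finite length. It is therefore finite over $W$. Its normalization $R$ is a discrete valuation ring of characteristic zero, finite over $W$, with residue field $k$. The resulting point of $\mathcal D(R)$ is the required lifting. ∎

**(4.2) Lemma**: *If $y\in\mathcal D\otimes\mathbb F_p$ specializes to $z$, the Newton type of $f_y$ is at most that of $f_z$.*

*Proof*: We may assume $y\ne z$. Choose a discrete valuation ring $V$ and a morphism $\operatorname{Spec}V\to\mathcal D\otimes\mathbb F_p$ sending the generic point to $y$ and the closed point to $z$. After a finite extension of its field of fractions, the varieties $K$ and $Q$ of the generic fibre are defined over that field, together with isogenies $K\times I\to A$ and $I\times Q\to B$.

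Being isogeny factors of varieties with good reduction, $K$ and $Q$ have good reduction [ST], and the isogenies extend over $V$. By the uniqueness in Poincaré's reducibility theorem, the reductions of $K$ and $Q$ are geometrically isogenous to the corresponding varieties for $f_z$. Now apply Grothendieck's specialization theorem to $K$, $I$ and $Q$. ∎

**(4.3)** For symmetric Newton polygons $\alpha,\beta,\gamma$ of dimensions $s,r,t$ we define the *excess*
$$\varepsilon(\alpha,\beta,\gamma)=i(\alpha\oplus\beta)+i(\beta\oplus\gamma)-h(\alpha)-h(\beta)-h(\gamma).$$
The bound in (2.6)(1) then equals $d(s,r,t)+\varepsilon(\alpha,\beta,\gamma)$.

**(4.4) Theorem**: *(1) Assume that $\varepsilon(\alpha',\beta',\gamma')\le0$ for all $(\alpha',\beta',\gamma')\le(\alpha,\beta,\gamma)$. Then every homomorphism over $k$ of Newton type $(\alpha,\beta,\gamma)$ lifts to a discrete valuation ring finite over $W(k)$, together with any adapted pair of polarizations.*

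*(2) If $\varepsilon(\alpha,\beta,\gamma)>0$, then over some algebraically closed field of characteristic $p$ there is a homomorphism of Newton type $(\alpha,\beta,\gamma)$ which is not liftable.*

*Proof*: In case (1), the hypothesis of (4.1) holds by (4.2) and (2.6)(1).

For (2), take $f\colon A\to B$ as in (2.6)(2), so that $\operatorname{td}(A,B)>d(s,r,t)$. The generic fibre of a lifting would have type $(s,r,t)$ by (1.3). Then (2.3) and (2.2) would give $\operatorname{td}(A,B)\le d(s,r,t)$, a contradiction. ∎

## 5 Proof of the main theorems

**(5.1)** From the definitions we get $h(\sigma_g)=d(g)$ and
$$i(\sigma_g)=\sum_{x=1}^g\Bigl(\Bigl\lfloor\frac{x-1}2\Bigr\rfloor+\Bigl\lfloor\frac x2\Bigr\rfloor\Bigr)=\binom g2 .$$
Hence
$$\varepsilon(\sigma_s,\sigma_r,\sigma_t)=\binom{r+s}2+\binom{r+t}2-d(s,r,t)=\frac{r(r-3)}2+(r-1)(s+t).\tag{5.1.1}$$

For $g\ge3$ let $\tau_g$ be the polygon of dimension $g$ with slopes $1/g$ and $1-1/g$. The symmetric polygons of dimension at most $4$ without slope $0$ are the following.

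| $\xi$ | $\sigma_0$ | $\sigma_1$ | $\sigma_2$ | $\tau_3$ | $\sigma_3$ | $\tau_4$ | $\tau_3\oplus\sigma_1$ | $\sigma_4$ |
|---|---|---|---|---|---|---|---|---|
| $h(\xi)$ | 0 | 1 | 3 | 4 | 6 | 5 | 7 | 10 |
| $i(\xi)$ | 0 | 0 | 1 | 1 | 3 | 1 | 3 | 6 |
| $2i(\xi)-h(\xi)$ | 0 | −1 | −1 | −2 | 0 | −3 | −1 | 2 |

The last row is the excess $\varepsilon(\sigma_0,\xi,\sigma_0)$ of an isogeny. By (1.5), the table also applies after adding an ordinary polygon.

**(5.2) Lemma**: *Every symmetric Newton polygon $\xi$ satisfies $i(\xi)\le h(\xi)$ and $i(\xi\oplus\sigma_1)\le h(\xi)$.*

*Proof*: The first inequality is immediate from the definitions. Let $g$ be the dimension of $\xi$ and put $\eta=\xi\oplus\sigma_1$. Then $\eta=\xi$ on $[0,g]$, and $\eta(g+1)=\xi(g)+\frac12$. Writing $\{\cdot\}$ for the fractional part, we obtain
$$h(\xi)-i(\eta)=2\sum_{x=1}^g\{\eta(x)\}-\lfloor\eta(g+1)\rfloor .$$
For an integer $n$ with $1\le n\le\eta(g+1)$, let $x_n$ be the largest integer in $[0,g]$ with $\eta(x_n)<n$. Then $\eta(x_n+1)\ge n$. The slopes of $\eta$ on $[0,g+1]$ are at most $\frac12$, so $n-\frac12\le\eta(x_n)<n$. Thus the $x_n$ are distinct elements of $\{1,\dots,g\}$ with $\{\eta(x_n)\}\ge\frac12$. There are $\lfloor\eta(g+1)\rfloor$ of them, so $h(\xi)-i(\eta)\ge0$. ∎

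**(5.3) Proof of Theorem A**: Put $s=a-r$ and $t=b-r$. Condition (ii) fails exactly when $r=2$ and $s+t\ge2$, or $r=3$ and $s+t\ge1$, or $r\ge4$. In each of these cases (5.1.1) is positive, so (i) fails by (4.4)(2).

Now assume (ii). By (4.4)(1) it suffices to show that $\varepsilon(\alpha,\beta,\gamma)\le0$ for all polygons of dimensions $s,r,t$.

If $r\le1$, then $\beta$ is ordinary (possibly of dimension zero) or equal to $\sigma_1$. By (5.2) we have $i(\alpha\oplus\beta)\le h(\alpha)$ and $i(\beta\oplus\gamma)\le h(\gamma)$, so the excess is at most $0$.

If $r\le3$ and $s=t=0$, the claim is the last row of the table.

There remains the case $r=2$, $s+t=1$. The excess is symmetric in $\alpha$ and $\gamma$, so we may take $s=0$ and $t=1$. If $\gamma$ is ordinary, the excess is $2i(\beta)-h(\beta)\le0$. Let $\gamma=\sigma_1$. The polygon $\beta$ is the sum of an ordinary polygon and some $\sigma_u$ with $u\le2$. The excess is then $\varepsilon(\sigma_0,\sigma_u,\sigma_1)$, which by (5.1.1) equals $-1,-1,0$ for $u=0,1,2$. ∎

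**(5.4) Proof of Theorem B**: (1) Both hypotheses on the Newton polygon $\beta$ pass to every $\beta'\le\beta$. Under either of them, $\beta'$ is the sum of an ordinary polygon and a polygon of the table other than $\sigma_4$. Hence $\varepsilon(\sigma_0,\beta',\sigma_0)\le0$. For any polarization $\lambda$ of the target, the pair $(f^*\lambda,\lambda)$ is adapted, and (4.4)(1) applies.

(2) By (2.6)(2) there are isogenous supersingular varieties $A,B$ of dimension $g$ with $\operatorname{td}(A,B)=g(g-1)$. Suppose that the geometric generic fibres of some liftings admit a homomorphism of rank $r$. By (2.3) and (2.2) we have $g(g-1)\le d(g-r,r,g-r)$. By (5.1.1) this means
$$\frac{r(r-3)}2+2(r-1)(g-r)\le0 .$$
For $g\ge4$ this fails whenever $2\le r\le g$. ∎

**(5.5) Proof of Theorem C**: Put $t=g-r$. The condition $rt\le r+t$ holds exactly when $\min(r,t)\le1$ or $r=t=2$. Assume this first. We claim that all polygons $\beta,\gamma$ of dimensions $r,t$ satisfy
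$$i(\beta\oplus\gamma)\le h(\beta)+h(\gamma).\tag{5.5.1}$$
If $\min(r,t)\le1$, this follows from (5.2). If $r=t=2$, then up to ordinary summands $\beta=\sigma_u$ and $\gamma=\sigma_v$ with $u,v\le2$. The claim becomes $\binom{u+v}2\le d(u)+d(v)$, that is $uv\le u+v$, which is true.

Let $f$ be the inclusion of an abelian subvariety, and choose $x$ as in (3.6). At $x$ the map $\pi$ is an isomorphism. This is an open condition, so $f_y$ is a closed immersion for every $y$ as in (4.1). By (2.6)(3) and (5.5.1) we have $\operatorname{td}(A_y,B_y)\le d(r)+d(t)$. Hence $f$ lifts to a discrete valuation ring by (4.1), and the lifting is again a closed immersion.

Now let $rt>g$. Applying (2.5)(2) to a supersingular variety over $\mathbb F$ gives a supersingular $B$ of dimension $g$ with $\operatorname{td}(B)=\binom g2$. It is isogenous to a power of an elliptic curve, so it has an abelian subvariety of dimension $r$. If this pair were liftable, (2.3) and (2.2) would give
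$$\binom g2\le d(r)+d(t)=\binom g2+g-rt,$$
a contradiction. ∎

**(5.6) Corollary**: *A homomorphism $A\to B$ of any rank is liftable if $A$ and $B$ have $p$-rank at least $\dim A-2$ and $\dim B-2$ respectively.*

*Proof*: The hypothesis passes to smaller Newton types. Up to ordinary summands we have $\alpha=\sigma_u$ and $\beta=\sigma_v$ with $u+v\le2$. The table shows that $i(\alpha\oplus\beta)\le h(\alpha)+\frac12h(\beta)$. The same holds with $\gamma$ in place of $\alpha$. Adding the two inequalities gives $\varepsilon\le0$, and (4.4)(1) applies. ∎

**(5.7)** The bounds on the $p$-rank in (5.6) and in Theorem B cannot be lowered. This follows from (4.4)(2), because $\varepsilon(\sigma_1,\sigma_2,\sigma_1)=1$ and $\varepsilon(\sigma_0,\sigma_4,\sigma_0)=2$, and ordinary summands do not change the excess.

The two parts of (4.4) do not cover every Newton type, since the excess is not monotone. For instance, isogenies in dimension $5$ with slopes $2/5$ and $3/5$ have excess $0$, while a smaller polygon has excess $2$. We make no claim about them.

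**(5.8) Corollary**: *For every $g\ge4$ there are an isogeny $f\colon A\to B$ of $g$-dimensional abelian varieties over a finite field of characteristic $p$ and a polarization $\lambda$ of $B$ such that the pair $(f,\lambda)$ is not liftable.*

*Proof*: Take $a=r=b=g$, and let $\mathcal D'\subset\mathcal D$ be the closed subscheme where $\lambda_A=(j\circ\pi)^*\lambda_B$. Let $Z$ be the closure of its generic fibre. A point of characteristic $p$ lies in $Z$ if and only if the corresponding pair $(f,\lambda_B)$ is liftable. Indeed, the local ring at that point of an irreducible component of $Z$ carries a lifting. Conversely, a lifting acquires level structures after localization and an integral extension of its base, and then defines a morphism to $Z$.

By Theorem A, the open subset $\mathcal D'\setminus Z$ of $\mathcal D'\otimes\mathbb F_p$ is nonempty. Being locally of finite type over $\mathbb F_p$, it has a point with finite residue field. ∎

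## Bibliography

[BW] O. Bültel, T. Wedhorn: *Congruence relations for Shimura varieties associated to some unitary groups*, J. Inst. Math. Jussieu **5** (2006), 229–261. The numbering cited is that of the arXiv version of 2002.

[CCO] C.-L. Chai, B. Conrad, F. Oort: *Complex multiplication and lifting problems*, Math. Surveys and Monographs **195**, AMS (2014).

[FC] G. Faltings, C.-L. Chai: *Degeneration of abelian varieties*, Springer (1990).

[KM] N. Katz, B. Mazur: *Arithmetic moduli of elliptic curves*, Annals of Math. Studies **108**, Princeton (1985).

[LZ] Z. Li, H. Zou: *Derived isogenies and isogenies for abelian surfaces*, arXiv:2108.08710.

[MFK] D. Mumford, J. Fogarty, F. Kirwan: *Geometric invariant theory*, 3rd ed., Springer (1994).

[Mu] D. Mumford: *Bi-extensions of formal groups*, in: Algebraic Geometry (Bombay 1968), Oxford Univ. Press (1969), 307–322.

[NO] P. Norman, F. Oort: *Moduli of abelian varieties*, Ann. of Math. **112** (1980), 413–439.

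[OM] F. Oort, D. Mumford: *Deformations and liftings of finite, commutative group schemes*, Invent. Math. **5** (1968), 317–334.

[OO] T. Oda, F. Oort: *Supersingular abelian varieties*, in: Proc. Internat. Symp. on Algebraic Geometry (Kyoto 1977), Kinokuniya (1978), 595–621.

[Oo1] F. Oort: *Finite group schemes, local moduli for abelian varieties, and lifting problems*, Compositio Math. **23** (1971), 265–296.

[Oo2] F. Oort: *Lifting algebraic curves, abelian varieties, and their endomorphisms to characteristic zero*, Proc. Symp. Pure Math. **46**, part 2 (1987), 165–195.

[Oo3] F. Oort: *Foliations in moduli spaces of abelian varieties*, J. Amer. Math. Soc. **17** (2004), 267–296.

[Oo4] F. Oort: *Foliations in moduli spaces of abelian varieties and dimension of leaves*, in: Algebra, Arithmetic, and Geometry, in honor of Yu. I. Manin, vol. II, Progress in Math. **270**, Birkhäuser (2009), 465–501.

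[Ra] M. Raynaud: *Faisceaux amples sur les schémas en groupes et les espaces homogènes*, Lecture Notes in Math. **119**, Springer (1970).

[RZ] M. Rapoport, T. Zink: *Period spaces for $p$-divisible groups*, Annals of Math. Studies **141**, Princeton (1996).

[ST] J.-P. Serre, J. Tate: *Good reduction of abelian varieties*, Ann. of Math. **88** (1968), 492–517.

[Vi] E. Viehmann: *Moduli spaces of $p$-divisible groups*, J. Algebraic Geom. **17** (2008), 341–374.
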